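# Mind the gap! Exponential inapproximability without a choiceless PCP theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Choiceless algorithms compute on unordered structures without ever breaking a symmetry of the input. Their polynomial-time version, CPT, has recently been separated from PTIME. We study what they can achieve on approximation problems.

Our first main result is that the Gap Exponential Time Hypothesis holds unconditionally in this model. To distinguish satisfiable 3CNF formulas of size $n$ from formulas in which every assignment violates a constant fraction of the clauses, a choiceless algorithm with counting must create $2^{\Omega(n)}$ objects. This bound is optimal. It persists in the presence of rank operators over all prime fields but one.

Our second main result is that the PCP theorem fails in the same model. A choiceless reduction from 3SAT which produces a gap $g$ needs $2^{\Omega(gn)}$ objects. In particular, reductions in fixed-point logic with counting or in CPT can only guarantee a gap of $O(\log n/n)$.

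## 1 Introduction

*"Mind the gap!"* is good advice for passengers of the London Underground, and it also sums up the theory of approximation. To show that Max-3SAT is hard to approximate, one shows that it is hard to tell satisfiable formulas from those which are far from satisfiable. The PCP theorem [1] creates such a gap by a polynomial-time reduction from 3SAT. The Gap Exponential Time Hypothesis, Gap-ETH [11, 20], asserts that bridging some constant gap takes exponential time.

In this paper we decide both statements for choiceless computation, and the answers go in opposite directions. Gap-ETH is true, and the PCP theorem is false. Neither result depends on the status of the exponential time hypotheses for unrestricted algorithms, for which see [21].

**Choiceless computation.** Choiceless Polynomial Time with counting (CPT) was introduced by Blass, Gurevich and Shelah [3]. Its programs may build arbitrarily nested objects over the input, but they cannot select one of several indistinguishable objects. CPT is strictly stronger than fixed-point logic with counting (FPC). For instance, it solves the isomorphism problem for Cai–Fürer–Immerman graphs [5] over ordered base graphs [10].

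A recent manuscript of OpenAI [22] shows that CPT does not capture PTIME, and a separation in the presence of rank operators and witnessed symmetric choice appears in [26]. The lower bound stated in [22] is superpolynomial. It comes from two linear systems on a three-dimensional grid which differ in a single equation, so it gives no constant gap.

**Definable inapproximability.** Atserias and Dawar [2] proved that FPC cannot separate satisfiable 3CNF formulas from those of value at most $7/8+\varepsilon$. Lower bounds for unique games and 2-to-2 games followed [25, 9]. These are bounds on the number of variables in counting logic, and such bounds do not restrict CPT.

In [2] the initial gap is constructed directly, and definable reductions are then used to transfer and amplify it. This leaves two basic questions. Does hardness of approximation extend to choiceless computation, and with what resource bound? And can a symmetric reduction *create* a constant gap, as the PCP theorem does? We know of no earlier answer to the second question even for FPC. We prove the following.

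- (a) Distinguishing value $1$ from value at most $1-\varepsilon$ requires $2^{\Omega(n)}$ objects on 3CNF formulas of size $O(n)$ (Theorem 1).
- (b) The optimal gaps, $1$ versus $7/8+\varepsilon$ for 3SAT and $1$ versus $1/2+\varepsilon$ for 3XOR, require $2^{n^{\Omega(1)}}$ objects (Theorem 2).
- (c) Creating a gap $g$ from 3SAT requires $2^{\Omega(gn)}$ objects (Theorem 14).

The bound in (a), and the bound in (c) for constant $g$, are attained by enumerating all assignments.

**Symmetries and supports.** Our formulas encode an overdetermined linear system $Mx=\beta$ over $\mathbb F_q$. The solutions of $Mz=0$ act on them as automorphisms. As in [3, 10], we show that every object created by a computation has a small *support*: it is fixed by all $z$ which vanish on some small set of variables. Three earlier ideas enter the proof.

1. From [22] we take the device of making local solutions into commutators of a Heisenberg group. The rank of an alternating form then constrains all subgroups of small index.
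2. We obtain $M$ from a balanced product [4, 23] of lossless expanders, following Lin and Hsieh [19]. We need their small-set expansion inequality with coefficients in arbitrary vector spaces, and prove it in this form. Expansion of this kind was used against sum-of-squares by Hopkins and Lin [17].
3. Rank operators over $\mathbb F_p$, $p\ne q$, are controlled by the action of an Abelian $q$-group. This technique is due to Grädel and Pakusa [13] and was developed further in [7].

The first two ideas combine to give supports of size $O(\log N)$ in structures with $N$ elements, with no further dependence on $n$. We then match the runs on $Mx=0$ and $Mx=\beta$ directly by means of local solutions. This loses only a constant factor and works for *every* right-hand side $\beta$. A random $\beta$ yields (a). A unit vector $\beta$, placed where a given reduction rarely looks, yields (c).

## 2 Choiceless computation with rank operators

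All structures are finite and relational, and logarithms without a base are binary. For a vector $f$ we write $|f|$ for the number of its non-zero entries.

A CNF formula is a structure whose elements are its variables and its clauses, with a unary relation for the clauses and binary relations for positive and negative occurrences. Its *value* $\mathrm{val}(\Phi)$ is the largest fraction of clauses satisfied by one assignment. In a 3CNF formula every clause has at most three literals. Systems of parity equations are encoded in the same way.

**The logic.** Fix a prime $q$. The formulas of $L^k_q$ use at most $k$ variables. They are built from atomic formulas by negation, arbitrary conjunctions, counting quantifiers $\exists^{\ge t}$, and the following *rank quantifiers*.

Let $p\neq q$ be a prime, let $C_1,\dots,C_m$ be matrices over $\mathbb F_p$ of a common format, and let $\bar u,\bar v$ be disjoint tuples of variables. Given formulas $\psi_1,\dots,\psi_m$ and values for their other free variables, let $Y_i$ be the $0/1$-matrix defined by $\psi_i(\bar u,\bar v)$. A rank quantifier binds $\bar u,\bar v$ and asserts that
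$$\operatorname{rank}_{\mathbb F_p}\Big(\sum_i Y_i\otimes C_i\Big)\ge t.$$

By the usual unfolding of fixed points, every sentence of FPC is equivalent to a sentence of some $L^k_q$. The same holds for sentences of rank logic [8] which do not use $\mathbb F_q$.

**Computations and programs.** A *$k$-interpretation* $I$ of dimension $m$ consists of $L^k_q$-formulas which define, in every structure $\mathfrak B$, a set of $m$-tuples, relations on this set, and a congruence $\approx$. The quotient structure is $I(\mathfrak B)$. One may instead factor by the equivalence relation generated by a definable relation. This is expressible after increasing $k$ by a constant factor.

A *$k$-computation* is a finite sequence of $k$-interpretations, applied one after the other. Its *stages* are the input and the structures so obtained. Its *width* on an input is the largest number of elements in a stage. We do not bound its length, and we do not ask for uniformity.

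A *$q$-free choiceless program* applies an initial interpretation and iterates a second one until a halting sentence holds. It then evaluates an output sentence or, if it is a reduction, an output interpretation. All of these are written in some $L^k_q$.

For first-order logic with the equicardinality quantifier, and with polynomial bounds on length and width, such programs define exactly CPT [14, Theorem 1]. Thus CPT-programs are $q$-free for every $q$. A program with rank operators for finitely many primes is $q$-free for some $q$.

Satisfiability of formulas of size $n$ can be decided in width $2^{O(n)}$. One constructs all sets of variables in order of increasing cardinality and tests each of them.

## 3 Exponential lower bounds for gap problems

In this section we prove the two inapproximability results.

**Theorem 1.** *For every prime $q$ there is an $\varepsilon>0$ with the following property. Suppose that a $q$-free choiceless program accepts all satisfiable 3CNF formulas and rejects all those of value at most $1-\varepsilon$. Then, for infinitely many $n$, it has width $2^{\Omega(n)}$ on a formula with $O(n)$ variables and clauses.*

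**Theorem 2.** *For every $\varepsilon>0$ there is an $\eta>0$ with the following property. A $2$-free choiceless program which separates satisfiable 3XOR instances from those of value at most $1/2+\varepsilon$ has width at least $2^{m^\eta}$ on an instance of size $m$, for infinitely many $m$. The same holds for 3CNF formulas and the value $7/8+\varepsilon$.*

Both rest on one construction, whose properties we state first.

**Theorem 3.** *For every prime $q$ there are $\varepsilon,\delta>0$ and, for infinitely many $n$, 3CNF formulas $\Phi_\beta$, $\beta\in\mathbb F_q^n$, such that:*

- *(a) each $\Phi_\beta$ has $\Theta(n)$ variables and clauses, and each variable occurs a bounded number of times;*
- *(b) $\Phi_0$ is satisfiable, and $\mathrm{val}(\Phi_\beta)\le 1-\varepsilon$ for some $\beta$;*
- *(c) if a $k$-computation has width at most $2^{\delta n/k}$ on $\Phi_0$, then for every $\beta$ its corresponding stages on $\Phi_0$ and $\Phi_\beta$ satisfy the same $L^k_q$-sentences.*

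*Proof of Theorem 1.* Let the program use $k$ variables, and suppose that its run on $\Phi_0$ has width at most $2^{\delta n/k}$. By (c), it halts on every $\Phi_\beta$ after the same number of steps and with the same answer. This contradicts (b). ∎

We prove Theorem 3 in two steps. We first derive it from four conditions on a linear system, and then construct systems which meet these conditions. Theorem 2 is deduced at the end of the section.

### Sufficient conditions on a linear system

Write $\mathbb F=\mathbb F_q$. We consider finite sets $P$ of *equations*, $Q$ of *variables* and $R$ of *sites*, with $n=|P|$, and matrices
$$M\in\{0,1\}^{P\times Q},\qquad G\in\mathbb F^{Q\times R},\qquad MG=0\ \text{ over }\mathbb F.$$
Let $Z=\{z\in \mathbb F^Q: Mz=0\}$. The columns of $G$ lie in $Z$. We require the following for arbitrarily large $n$, with constants $\ell\ge2$, $\Delta,\kappa\ge1$ and $\gamma>0$ which depend only on $q$.

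- (I) Every row of $M$ has exactly $\ell$ ones. Every column of $M$ and every row of $G$ has at most $\Delta$ non-zero entries.
- (II) $|Q|\le n/(10q)$.
- (III) If $w\in\mathbb F^P$ and $0<|w|\le\gamma n$, then $wM\neq0$.
- (IV) Let $W$ be a finite-dimensional $\mathbb F$-vector space and let $f\in W^Q$ with $|f|\le\gamma n$. Then there is $w\in W^P$ with
$$|w|\le\kappa|f|\qquad\text{and}\qquad |f-wM|\le\kappa|fG|.$$

Here $w$ and $f$ are row vectors. The vector-valued form of (IV) lets us treat a whole space of linear forms at the cost of one.

Let $Q_i$ be the set of variables of equation $i$. Put $K=\gamma n/(2\kappa)$, and call a set $T\subseteq Q$ *small* if $|T|\le K$. We assume that $K\ge\ell$. In particular $\gamma n\ge2$, so the sets $Q_i$ are distinct by (III).

**Local solutions.** For a small set $T$, let $L(T)$ be the space of all $f\in\mathbb F^Q$ which vanish outside $T$ and satisfy $fG=0$. Regard a basis of $L(T)$ as a single vector with entries in $W=\mathbb F^{\dim L(T)}$, and apply (IV). We obtain a set $\mathrm{cl}(T)\subseteq P$ with
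$$|\mathrm{cl}(T)|\le\kappa|T|\le\gamma n/2$$
such that every $f\in L(T)$ equals $w_fM$ for some $w_f$ which vanishes outside $\mathrm{cl}(T)$.

By (III), $w_f$ is the only solution of $wM=f$ with $|w|\le\gamma n/2$. Hence it is linear in $f$ and does not depend on $T$. Given $\beta\in\mathbb F^P$, we call $x\in\mathbb F^Q$ *$T$-good* if
$$fx=w_f\beta\qquad\text{for all }f\in L(T).$$

**Lemma 4.** *Let $T'\subseteq T$ be small.*

- *(a) There is a $T$-good vector $x$. The $T$-good vectors are precisely those which agree on $T$ with $x+z$ for some $z\in Z$.*
- *(b) Every $T$-good vector is $T'$-good. Every $T'$-good vector agrees on $T'$ with a $T$-good vector.*
- *(c) If $(Mx)_i=\beta_i$ for all $i\in\mathrm{cl}(T)$, then $x$ is $T$-good. If $x$ is $Q_i$-good, then $(Mx)_i=\beta_i$.*

*Proof.* Every $f=w_fM$ in $L(T)$ annihilates $Z$. Conversely, every $f$ which annihilates $Z$ satisfies $fG=0$. So $L(T)$ is the annihilator of $Z|_T$ in $\mathbb F^T$. Since $f\mapsto w_f\beta$ is linear, (a) follows.

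The first part of (b) holds because $L(T')\subseteq L(T)$. For the second part, take any $T$-good vector and add the element of $Z$ given by (a) for $T'$.

The first part of (c) follows from $fx=w_fMx$. For the second part, the $i$-th row $f$ of $M$ lies in $L(Q_i)$, and $w_f$ is the $i$-th unit vector. ∎

### From linear systems to formulas

For $j\in Q$ let $R_j=\{r: G_{jr}\ne0\}$. The structure $\mathfrak A_\beta$ has the *nodes* $(j,\alpha,c)$ with $j\in Q$, $\alpha\in\mathbb F^{R_j}$ and $c\in\mathbb F$. It has two relations.

- The $q$-ary relation $\mathrm{Pos}$ contains all tuples $((j,\alpha,c),(j,\alpha,c+1),\dots,(j,\alpha,c+q-1))$.
- The $\ell$-ary relation $\mathrm{Neg}$ contains all tuples $((j,\alpha|_{R_j},c_j))_{j\in Q_i}$ with $i\in P$, $\alpha\in\mathbb F^R$ and $\sum_{j\in Q_i}c_j\ne\beta_i$. Here each $Q_i$ is listed in a fixed order.

By (I) and (II) there are $O(n)$ nodes and $\Theta(n)$ tuples, and each node lies in a bounded number of tuples.

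Read the nodes as Boolean variables, the tuples in $\mathrm{Pos}$ as clauses of positive literals, and the tuples in $\mathrm{Neg}$ as clauses of negative literals. We obtain $\Phi_\beta$ by replacing each such clause $(\lambda_1,\dots,\lambda_t)$ with
$$(\lambda_1\vee y_1),\quad(\neg y_1\vee\lambda_2\vee y_2),\quad\dots,\quad(\neg y_{t-1}\vee\lambda_t),$$
using fresh variables for every tuple. Thus $\Phi_\beta=J(\mathfrak A_\beta)$ for a fixed first-order interpretation $J$. As usual, boundedly many copies of a tuple are coded by equality patterns. Part (a) of Theorem 3 is now clear.

**Lemma 5.** *The formula $\Phi_0$ is satisfiable. If every $x\in\mathbb F^Q$ violates at least $t$ equations of $Mx=\beta$, then every assignment violates at least $t/\Delta$ clauses of $\Phi_\beta$. For some $\beta$ this holds with $t=n/4$.*

*Proof.* It suffices to consider the clauses before splitting. For $\beta=0$, make exactly the nodes $(j,\alpha,0)$ true.

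Given any assignment, choose $x_j$ such that $(j,0,x_j)$ is true. Suppose that this is impossible for $u$ variables $j$, and choose $x_j$ arbitrarily for these. Then at least $u$ positive clauses are violated. At least $t-\Delta u$ equations are violated by $x$ and contain none of these variables, and each of them yields a violated negative clause. The total is at least $u+\max(0,t-\Delta u)\ge t/\Delta$.

Finally choose $\beta$ uniformly at random, as in [2]. By Hoeffding's inequality, a fixed $x$ satisfies at least $3n/4$ equations with probability at most $e^{-n/8}$. By (II) there are at most $e^{n/10}$ vectors $x$. ∎

This proves part (b) of Theorem 3.

### Supports of logarithmic size

Let $H=\mathbb F^R\times\mathbb F^R\times Z$, with the multiplication
$$(\sigma,\tau,z)(\sigma',\tau',z')=(\sigma+\sigma',\ \tau+\tau',\ z+z'+G(\tau\sigma')),$$
where $\tau\sigma'$ is the coordinatewise product. This is a group, and we identify $Z$ with its central subgroup $\{(0,0,z)\}$. The commutator of the two displayed elements is $G(\tau\sigma'-\tau'\sigma)\in Z$.

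The group acts on the nodes by
$$(\sigma,\tau,z)\cdot(j,\alpha,c)=\Big(j,\ \alpha+\sigma|_{R_j},\ c+z_j+\sum_{r\in R_j}G_{jr}\tau_r\alpha_r\Big).$$
This action preserves $\mathrm{Pos}$. It changes the sum $\sum_{j\in Q_i}c_j$ of a tuple in $\mathrm{Neg}$ by $(Mz+MG(\tau\alpha))_i=0$. So $H$ acts by automorphisms on $\mathfrak A_0$, and hence on every stage of a computation on $\mathfrak A_0$.

Let $Z_T=\{z\in Z:z|_T=0\}$. We say that $T$ *supports* an object if $Z_T$ fixes it. Since $Z$ is Abelian, $T$ then supports its entire $Z$-orbit.

**Lemma 6.** *Let $H$ act on a set with at most $N$ elements. If an element $a$ has a small support, then it has a support of size at most $2\kappa\log N$.*

*Proof.* Let $T$ be a small support. Let $H^a$ be the stabiliser of $a$ and $Z^a=H^a\cap Z$. The projection $U$ of $H^a$ to $\mathbb F^R\times\mathbb F^R$ is a subspace of codimension at most $\log N$.

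Let $L$ be the space of all $f\in\mathbb F^Q$ which vanish outside $T$ and annihilate $Z^a$. Commutators of elements of $H^a$ lie in $Z^a$. So for $f\in L$ the bilinear form
$$((\sigma,\tau),(\sigma',\tau'))\longmapsto\sum_{r\in R}(fG)_r(\tau_r\sigma'_r-\tau'_r\sigma_r)$$
vanishes on $U\times U$. Its rank is therefore at most $2\log N$. On the other hand its rank is $2|fG|$, and hence $|fG|\le\log N$.

If $(fG)_r\ne0$ for some $f\in L$, then this holds for at least half of all $f\in L$. By averaging, there are at most $2\log N$ such sites $r$. Regard a basis of $L$ as one vector $\mathbf f\in W^Q$. Then $|\mathbf f|\le|T|$ and $|\mathbf fG|\le2\log N$. By (IV) there is $\mathbf w$ such that $\mathbf f-\mathbf wM$ vanishes outside a set $T'$ of size at most $2\kappa\log N$.

For $z\in Z_{T'}$ we have $\mathbf fz=(\mathbf f-\mathbf wM)z=0$. As $L$ is the annihilator of $Z^a|_T$, it follows that $z$ agrees on $T$ with an element of $Z^a$. Thus $z\in Z^a+Z_T=Z^a$, and $T'$ supports $a$. ∎

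### Matching two computations

Fix $\beta$ and $k$, and let $s\ge1$ satisfy $2ks\le K$. Every set of variables used in the next two proofs has size at most $2ks$ and is therefore small.

**Definition 7.** Let $H$ act by automorphisms on $\mathfrak B$, and let $\mathfrak B'$ have the same signature. An *$s$-alignment* of $\mathfrak B$ with $\mathfrak B'$ consists of the following data:

- for each element $a$ of $\mathfrak B$, a set $T(a)\subseteq Q$ of size at most $s$ which depends only on the $Z$-orbit of $a$;
- for each $T(a)$-good $x$, an element $x*a$ of $\mathfrak B'$.

We write $T(O)$ for the set belonging to an orbit $O$, and $T(\bar a)$ for the union of the sets belonging to the entries of a tuple. We require:

- (A1) $x*a$ depends only on $x|_{T(a)}$ and $a$, and $(x+z)*a=x*(za)$ for $z\in Z$.
- (A2) The universe of $\mathfrak B'$ is partitioned into sets $O'$, one for each $Z$-orbit $O$, such that $a\mapsto x*a$ is a bijection $O\to O'$ for every $T(O)$-good $x$.
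- (A3) If $\bar a$ has length at most $k$ and $x$ is $T(\bar a)$-good, then $\bar a$ and $x*\bar a$ satisfy the same atomic formulas.

By (A1) and (A2), the set $T(a)$ supports $a$. One should think of a good vector as an isomorphism which is only defined near its set of variables.

**Lemma 8.** *In an $s$-alignment, (A3) holds for all formulas of $L^k_q$.*

*Proof.* We use induction on formulas. The Boolean cases are immediate. By Lemma 4(b) we may assume that $\bar a$ interprets just the free variables. Put $T_0=T(\bar a)$, and call a vector *admissible for $T$* if it is $(T_0\cup T)$-good and agrees with $x$ on $T_0$. Admissible vectors $y$ exist by Lemma 4(b), and they satisfy $y*\bar a=x*\bar a$.

*Counting quantifiers.* For each orbit $O$ choose $y_O$ admissible for $T(O)$. By (A2), the maps $b\mapsto y_O*b$ combine to a bijection between the universes. By induction, this bijection preserves the quantified formula.

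*Rank quantifiers.* Let $\mathbb K$ be an extension of $\mathbb F_p$ which contains a primitive $q$-th root of unity $\omega$. It exists because $p\ne q$, and ranks are unchanged over $\mathbb K$.

The row tuples and the column tuples over $\mathfrak B$ are partitioned into *boxes* $B=O_1\times\dots\times O_m$. Put $T(B)=\bigcup_iT(O_i)$ and $B'=O_1'\times\dots\times O_m'$. Every $T(B)$-good $y$ induces a linear isomorphism $v\mapsto y*v$ from $\mathbb K^B$ to $\mathbb K^{B'}$.

The elementary Abelian $q$-group $Z_{T_0}$ acts on $\mathbb K^B$. By Maschke's theorem,
$$\mathbb K^B=\bigoplus_\chi V_{B,\chi},\qquad V_{B,\chi}=\{v: zv=\omega^{\chi(z)}v\text{ for all }z\in Z_{T_0}\},$$
where $\chi$ ranges over the linear forms on $Z_{T_0}$. If $V_{B,\chi}\neq0$, then $\chi(z)$ depends only on $z|_{T(B)}$. So for each $\chi$ which occurs in some box we can fix a vector $f_\chi\in\mathbb F^Q$ such that $\chi(z)=f_\chi z$ and $f_\chi$ vanishes outside a set $T_\chi$ of size at most $ks$. We use the same $f_\chi$ for all boxes.

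For $v\in V_{B,\chi}$ define
$$Sv=\omega^{-f_\chi y}\,(y*v),\qquad\text{where $y$ is admissible for }T(B)\cup T_\chi .$$
This does not depend on $y$. Indeed, by Lemma 4(a), any other choice agrees on $T_0\cup T(B)\cup T_\chi$ with $y+z$ for some $z\in Z_{T_0}$. This multiplies $y*v$ by $\omega^{\chi(z)}$ and the scalar in front by $\omega^{-\chi(z)}$.

Now fix one $y_0$ admissible for $T(B)$. By the same argument, on each $V_{B,\chi}$ the map $S$ is a non-zero multiple of $v\mapsto y_0*v$. Hence $S:\mathbb K^B\to\mathbb K^{B'}$ is invertible. Taking all boxes together, we obtain invertible maps $S_{\rm row}$ and $S_{\rm col}$.

Let $Y_i$ and $Y_i'$ be the matrices of $\psi_i$ in $(\mathfrak B,\bar a)$ and $(\mathfrak B',x*\bar a)$. Consider their submatrices $Y$ and $Y'$ for a row box $B_1$ and a column box $B_2$. Since $Z_{T_0}$ fixes $\bar a$, the matrix $Y$ commutes with $Z_{T_0}$ and maps $V_{B_2,\chi}$ into $V_{B_1,\chi}$. Choose a single $y$ which is admissible for $T(B_1)\cup T(B_2)\cup T_\chi$. By induction,
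$$Y'(y*v)=y*(Yv)\qquad\text{for }v\in V_{B_2,\chi}.$$
Multiplying by $\omega^{-f_\chi y}$ gives $Y'Sv=SYv$. Thus $Y_i'S_{\rm col}=S_{\rm row}Y_i$ for all $i$, and $\sum_iY_i\otimes C_i$ and $\sum_iY'_i\otimes C_i$ have the same rank. ∎

Forming tuples makes supports grow. Lemma 6 shrinks them again after every step, so that nothing is lost along a computation.

**Lemma 9.** *Suppose that $\mathfrak B$ has an $s$-alignment with $\mathfrak B'$. Let $I$ be a $k$-interpretation such that $I(\mathfrak B)$ has at most $N$ elements, where $2\kappa\log N\le s$. Then $I(\mathfrak B)$ has an $s$-alignment with $I(\mathfrak B')$.*

*Proof.* An element $b=[\bar a]$ of $I(\mathfrak B)$ has the small support $T(\bar a)$. By Lemma 6 we can choose supports $T(b)$ of size at most $s$, one for each $Z$-orbit. For $T(b)$-good $x$ we set
$$x*b=[\,y*\bar a\,],$$
where $\bar a$ represents $b$, and $y$ is $(T(b)\cup T(\bar a))$-good and agrees with $x$ on $T(b)$. By Lemma 8, the tuple $y*\bar a$ belongs to the domain of the interpretation in $\mathfrak B'$.

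We check that this is well defined. Another choice $y'$ agrees on $T(b)\cup T(\bar a)$ with $y+z$, for some $z\in Z_{T(b)}$. Since $T(b)$ supports $b$, we have $z\bar a\approx\bar a$. Lemma 8 gives
$$y'*\bar a=y*(z\bar a)\approx y*\bar a.$$
To compare two representatives of $b$, use one vector $y$ which is good for $T(b)$ and both representatives together, and apply Lemma 8 again.

The first half of (A1) is clear. The second half follows by using $y+z$ in place of $y$.

For (A3), choose representatives of the arguments of an atomic formula. Their total length is at most $k$, because the defining formula has at most $k$ variables. By Lemma 4(b) we can change $x$ outside the sets of these arguments so that it also becomes good for the representatives. Now apply Lemma 8.

For (A2), put $O'=\{x*b:b\in O\}$. By (A1) and Lemma 4(a), this set is independent of $x$. By (A3) for equality, the maps $O\to O'$ are injective, and sets $O'$ belonging to different orbits are disjoint.

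Finally, let $[\bar c]$ be an element of $I(\mathfrak B')$. By (A2) for $\mathfrak B$, we have $\bar c=y*\bar a$ for some $\bar a$ and some $T(\bar a)$-good $y$. By Lemma 8, $\bar a$ represents an element $b$. Change $y$ outside $T(\bar a)$ so that it becomes $(T(\bar a)\cup T(b))$-good. Then $[\bar c]=y*b$. ∎

**Proposition 10.** *Let $\delta_0=\gamma/(8\kappa^2)$. Suppose that a $k$-computation has width $N\le2^{\delta_0n/k}$ on $\mathfrak A_0$, and let $s=2\kappa\log N$. Then, for every $\beta$, each stage on $\mathfrak A_0$ has an $s$-alignment with the corresponding stage on $\mathfrak A_\beta$. The sets $T(a)$ can be chosen independently of $\beta$.*

*Proof.* The bound on $N$ gives $2ks\le K$. For the input we put
$$T(j,\alpha,c)=\{j\},\qquad x*(j,\alpha,c)=(j,\alpha,c+x_j).$$
Condition (A1) is clear. If $Z|_{\{j\}}=\mathbb F$, then each set $\{(j,\alpha,c):c\in\mathbb F\}$ is an orbit, and it is mapped onto itself. Otherwise it consists of fixed points, and all $\{j\}$-good vectors have the same entry $x_j$. This gives (A2).

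The map induced by $x$ preserves equality and $\mathrm{Pos}$ in both directions. Consider a tuple of the form $((j,\alpha|_{R_j},c_j))_{j\in Q_i}$. A vector which is good for it adds $\beta_i$ to $\sum_jc_j$, by Lemma 4(c). So the tuple is in $\mathrm{Neg}$ in $\mathfrak A_0$ if, and only if, its image is in $\mathrm{Neg}$ in $\mathfrak A_\beta$. No tuple of another form, nor its image, is in $\mathrm{Neg}$. This proves (A3).

Now apply Lemma 9 repeatedly. The supports chosen in its proof depend only on the action of $H$ on the stages over $\mathfrak A_0$. ∎

Let $J$ use $k_0$ variables. A $k$-computation on $\Phi_0$, preceded by $J$, is a $kk_0$-computation on $\mathfrak A_0$ of the same width. Hence Proposition 10 and Lemma 8 give part (c) of Theorem 3, with $\delta=\delta_0/k_0$.

### Constructing the linear systems

It remains to find matrices with properties (I)–(IV). Let $\Gamma$ range over the groups $\mathrm{SL}_2(\mathbb F_p)$, $p$ prime. We need unbalanced lossless expanders on which $\Gamma$ acts freely. Such graphs are known. We include a short proof along the lines of Golowich [12] and Cohen, Roth and Ta-Shma [6], since we need two of them over the same group.

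**Lemma 11.** *For all $\epsilon,\theta\in(0,1)$ there are $d,D,m\in\mathbb N$ and $\mu>0$ such that for each $\Gamma$ there is a bipartite graph $(E,V)$ with the following properties.*

- *$\Gamma$ acts by automorphisms, and freely on both $E$ and $V$.*
- *$|E|=m|\Gamma|$ and $|V|\le\theta|E|$.*
- *Vertices in $E$ have degree $d$, and vertices in $V$ have degree at most $D$.*
- *Every $S\subseteq E$ with $|S|\le\mu|\Gamma|$ has at least $(1-\epsilon)d|S|$ neighbours.*

*Proof.* Let $t=\lceil4/\epsilon\rceil$. There is $\nu>0$ such that for all large $m$ the following *gadget* exists. It has $m$ left vertices of degree $t$ and a right side $U$ with $|U|\le\theta m/t$, and any $a\le\nu m$ left vertices have at least $(1-\epsilon/2)ta$ neighbours.

To see this, take $|U|\ge\theta m/(2t)$ divisible by $t$, split $U$ into $t$ equal parts, and give each left vertex a random neighbour in each part. Some set of size $a$ fails with probability at most $\binom ma2^{ta}(ta/|U|)^{2a}$. For small $\nu$ this is at most $4^{-a}$.

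Let $\lambda=\nu/(2t^3)$. By Selberg's theorem, the groups $\Gamma$ have expanding Cayley graphs of bounded degree (see [16]). Adding loops, taking a power and repeating generators, we obtain symmetric lists $g_1,\dots,g_b\in\Gamma$ whose Cayley graphs have all non-trivial normalised eigenvalues in $[-\lambda,\lambda]$. Here $b$ is independent of $\Gamma$, and we take it so large that the gadget exists for $m=b^t$. Identify the left side of the gadget with $[b]^t$.

Let $E=\Gamma\times[b]^t$ and $V=\Gamma\times[t]\times U$, with $\Gamma$ acting by left multiplication. The *$h$-th corner* of $e=(g,i_1,\dots,i_t)$ is $gg_{i_h}$. Join $e$ to $(gg_{i_h},h,u)$ for every $h$ and every gadget neighbour $u$ of $(i_1,\dots,i_t)$. The $m$ vertices with $h$-th corner $g$ then form a copy of the gadget together with $\{g\}\times\{h\}\times U$. The first three properties hold with $d=t^2$ and $D=m$.

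Let $\mu=\lambda\nu m/t$ and $|S|\le\mu|\Gamma|$. Call $(g,h)$ *heavy* if more than $\nu m$ members of $S$ have $h$-th corner $g$. The set $B$ of all $g$ which occur in a heavy pair satisfies
$$|B|\le t|S|/(\nu m)\le\lambda|\Gamma|.$$
For $h\ne h'$, the $h$-th and $h'$-th corners of a random $e\in E$ are the ends of a random walk of length two in the Cayley graph. By the expander mixing lemma, both lie in $B$ for at most
$$m|B|\,(|B|/|\Gamma|+\lambda)\le2\lambda m|B|\le|S|/t^2$$
vertices $e$.

If a vertex has $c$ heavy corners, then $c\le1+c(c-1)$. Summing over $S$, we find at most $2|S|$ heavy corners in total. The remaining corners lie in copies of the gadget in which $S$ expands. So $S$ has at least $(1-\epsilon/2)t(t-2)|S|\ge(1-\epsilon)t^2|S|$ neighbours. ∎

We record two standard consequences for $S\subseteq E$ with $|S|\le\mu|\Gamma|$. Both hold because the number of edges leaving $S$ exceeds the number of its neighbours by at most $\epsilon d|S|$.

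- (E1) For every $A\subseteq V$, there are at most $|A|+\epsilon d|S|$ edges between $S$ and $A$.
- (E2) At most $\epsilon d|S|$ vertices have more than one neighbour in $S$, and at least $(1-2\epsilon)d|S|$ vertices have exactly one.

We apply Lemma 11 twice, with $\theta=1/(20q)$. First we take $X'=(E',V')$ with $\epsilon'=1/20$ and constants $d',D',m'$. Then we take $X=(E,V)$ with
$$\epsilon=\frac1{20D'}$$
and constants $d,D,m$. Let $\mu$ be valid for both graphs, and let $\Delta=\max(d,d',D,D')$.

Write $[\cdot,\cdot]$ for the orbit of a pair under the diagonal action of $\Gamma$. We set
$$P=(E\times E')/\Gamma,\qquad Q^1=(E\times V')/\Gamma,\qquad Q^2=(V\times E')/\Gamma,\qquad R=(V\times V')/\Gamma,$$
and $Q=Q^1\uplus Q^2$. The matrices are defined as follows, where $\sim$ denotes adjacency.

- Row $[e,e']$ of $M$ has ones at $[e,v']$ for $v'\sim e'$ and at $[v,e']$ for $v\sim e$.
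- Row $[e,v']$ of $G$ has the entry $1$ at $[v,v']$ for $v\sim e$.
- Row $[v,e']$ of $G$ has the entry $-1$ at $[v,v']$ for $v'\sim e'$.

In row $[e,e']$ of $MG$, each pair $v\sim e$, $v'\sim e'$ contributes once with each sign. So $MG=0$.

Since the actions are free, the incidence graphs $(P,Q^2)$ and $(Q^1,R)$ are disjoint unions of copies of $X$. Likewise $(P,Q^1)$ and $(Q^2,R)$ are disjoint unions of copies of $X'$. All four inherit (E1) and (E2) for sets of size at most $\mu|\Gamma|$.

### Checking the four conditions

We have $n=mm'|\Gamma|$. Put $\ell=d+d'$, $\kappa=\max(\Delta,8)$ and $\gamma=\mu/(\Delta^2mm')$. Condition (I) holds by construction. Condition (II) holds because $|Q|\le2\theta n$. Condition (III) follows from (E2): if $0<|w|\le\gamma n$, then some variable occurs in exactly one equation $i$ with $w_i\ne0$.

**Lemma 12.** *Condition (IV) holds.*

*Proof.* For $f\in W^Q$, let $F_1\subseteq Q^1$ and $F_2\subseteq Q^2$ be the sets of its non-zero positions, and put
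$$\|f\|=d|F_1|+d'|F_2|.$$
As long as it decreases $\|f\|$, subtract from $f$ a row of $M$ multiplied by some $c\in W$. This takes at most $\Delta|f|$ steps and does not change $fG$. It therefore suffices to prove $\|f\|\le8|fG|$ when no such step is possible and $|f|\le\Delta\gamma n$. In this situation $F_1$, $F_2$ and their neighbourhoods in $P$ all have size at most $\mu|\Gamma|$.

A *wedge* is a triple $(j_1,i,j_2)\in F_1\times P\times F_2$ such that $j_1,j_2\in Q_i$ and $f_{j_1}=f_{j_2}$. We estimate the number $\Sigma$ of wedges in two ways.

*Upper bound.* For $i\in P$ and $c\in W\setminus\{0\}$, let $a=a(i,c)$ be the fraction of the $d'$ positions in $Q_i\cap Q^1$ at which $f$ equals $c$. Define $b=b(i,c)$ likewise for the $d$ positions in $Q_i\cap Q^2$. Then $\Sigma=dd'\sum_{i,c}ab$.

Subtracting $c$ times row $i$ changes $\|f\|$ by at most $dd'(2-2a-2b)$. Hence $a+b\le1$. Put $\tilde a=\max(a-\epsilon',0)$ and $\tilde b=\max(b-\epsilon,0)$. Then
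$$ab\le\epsilon a+\epsilon'\tilde b+\tilde a\tilde b\le\epsilon a+\epsilon'\tilde b+\tfrac14(\tilde a+\tilde b).$$

For each $c$, apply (E1) to the set of equations with $a>\epsilon'$ and the set of positions in $Q^1$ with value $c$. Do the same for $b$, and sum over $c$. This gives the first two of the inequalities
$$d'\sum_{i,c}\tilde a\le|F_1|,\qquad d\sum_{i,c}\tilde b\le|F_2|,\qquad d'\sum_{i,c}a\le D'|F_1|.$$
The third holds because a variable in $Q^1$ occurs in at most $D'$ equations. Since $\epsilon D'=\epsilon'=1/20$, we conclude that
$$\Sigma\le\big(\tfrac14+\tfrac1{20}\big)\|f\|=0.3\,\|f\|.$$

*Lower bound.* For $h=1,2$, let $U_h$ be the set of sites with exactly one neighbour in $F_h$, and let $U_h^+$ be the set of sites with more than one. By (E2),
$$|U_1|+|U_2|\ge0.9\,\|f\|,\qquad|U_1^+|+|U_2^+|\le0.05\,\|f\|.$$
Let $U_0$ be the set of all $r\in U_1\cap U_2$ with $(fG)_r=0$. A site $r\in U_1$ lies in $U_2^+$, or lies in $U_0$, or satisfies $(fG)_r\ne0$. The symmetric statement holds for $U_2$. Therefore
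$$0.85\,\|f\|\le2|U_0|+2|fG|.$$

A site $[v,v']\in U_0$ has neighbours $[e,v']\in F_1$ and $[v,e']\in F_2$ at which $f$ has the same value. Together with $[e,e']$ they form a wedge. This wedge determines the site: once a representative $(e,e')$ of its equation is fixed, freeness determines $v$ and $v'$. So $|U_0|\le\Sigma$.

The two bounds give $0.25\,\|f\|\le2|fG|$, as required. ∎

Theorem 3 is now proved.

### Amplifying the gap

For Theorem 2 we use parallel repetition and a three-query test on Hadamard codes, in the manner of Håstad [15] and Khot [18]. We need the following form of Raz's theorem [24]. If a two-prover game with answer sets of bounded size has value at most $1-\zeta$, then its $t$-fold repetition has value at most $\rho^t$, where $\rho<1$ depends only on $\zeta$ and the size bound.

*Proof of Theorem 2.* Let $q=2$. Call the pairs $\{(j,\alpha,0),(j,\alpha,1)\}$ *cells*. A *constraint* is the tuple of cells underlying a tuple in $\mathrm{Neg}$.

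Consider the following game on $\mathfrak A_\beta$. The verifier picks a random constraint and one of its $\ell$ cells. The first prover receives the constraint and names a tuple over its cells which is not in $\mathrm{Neg}$. The second prover receives the cell and names one of its nodes. They win if their answers agree.

For $\beta=0$ the game has value $1$. Now let $\beta$ be as in the last part of Lemma 5. Then every strategy of the second prover violates at least $n/4$ of the $O(n)$ constraints, already among those with $\alpha=0$. So for some constant $t$, the $t$-fold repetition has value at most $\varepsilon^2$.

For a pair $(u,v)$ of questions in the repeated game, the answer sets $\Lambda_u$ and $\Lambda_v$ are affine spaces over $\mathbb F_2$. The winning condition is given by an affine map $\pi:\Lambda_u\to\Lambda_v$. We introduce variables $X_{1,u}(h)$ and $X_{2,u}(h)$ for all affine functions $h:\Lambda_u\to\mathbb F_2$, and variables $X_{3,v}(h')$ for all affine functions $h':\Lambda_v\to\mathbb F_2$. For all $(u,v)$, $h$, $h'$ and $c\in\mathbb F_2$ we include the equation
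$$X_{1,u}(h)+X_{2,u}(h+h'\circ\pi+c)+X_{3,v}(h')=c.$$
For $\beta=0$ this system is satisfied by evaluating each function at the winning answer.

Given any assignment, put
$$\hat X_{i,u}(\lambda)=\mathbb E_h\,(-1)^{X_{i,u}(h)+h(\lambda)}\qquad(\lambda\in\Lambda_u),$$
and define $\hat X_{3,v}$ likewise. The maps $h\mapsto(-1)^{h(\lambda)}$ are exactly those characters of the group of affine functions which are non-trivial on the constant $1$. Suppose that a fraction $(1+\xi)/2$ of the equations holds. Fourier expansion, followed by the Cauchy–Schwarz inequality and Parseval's identity, gives
$$\xi=\mathbb E_{u,v}\sum_\lambda\hat X_{1,u}(\lambda)\hat X_{2,u}(\lambda)\hat X_{3,v}(\pi\lambda)\le\Big(\mathbb E_{u,v}\sum_\lambda\hat X_{1,u}(\lambda)^2\,\hat X_{3,v}(\pi\lambda)^2\Big)^{1/2}.$$
The provers can use the squared coefficients as probabilities for their answers. So the last expectation is at most the value of the game, and $\xi\le\varepsilon$ for our $\beta$.

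Replacing each equation by its four clauses gives a 3CNF formula. It is satisfiable for $\beta=0$ and has value at most $7/8+\varepsilon/8$ for our $\beta$.

Each variable, equation and clause can be named by an answer, which is a tuple of at most $t\ell$ nodes, together with a bounded amount of data describing affine functions relative to this answer. Equality of the named objects is first-order definable, because $\mathrm{Pos}$ identifies the cells. Hence both instances are obtained from $\mathfrak A_\beta$ by fixed first-order interpretations, and they have size $m=\Theta(n^t)$. By Proposition 10 and Lemma 8, a separating program needs width $2^{\Omega(n)}$. Any $\eta<1/t$ will therefore do. ∎

## 4 Exact satisfiability vs. gap satisfiability

The gap in Theorem 3 was built into the right-hand side $\beta$. The classical route would be to start from an exact lower bound and to apply the PCP theorem. We now show that no choiceless reduction can take this route.

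The reason is that a satisfied clause of the output depends, through its support and that of one true literal, on only $O(\log N)$ equations. So there is an equation on which few clauses depend, and a reduction hardly reacts when its right-hand side is changed.

We keep the formulas $\Phi_\beta$ and the constants of Section 3. Let $e_i\in\mathbb F^P$ denote the $i$-th unit vector.

**Lemma 13.** *Let $k\ge2$. Suppose that a $k$-computation has width $N\le2^{\delta n/k}$ on $\Phi_0$ and maps $\Phi_0$ to a CNF formula $\Psi$, with clauses of any length. Then there is $i\in P$ such that $\Phi_{e_i}$ is unsatisfiable and is mapped to a CNF formula $\Psi'$ with*
$$\mathrm{val}(\Psi')\ge\mathrm{val}(\Psi)-\frac{8\kappa^2\log N}{n}.$$

*Proof.* Let $s=2\kappa\log N$. By Proposition 10, $\Psi$ has an $s$-alignment with the output on each $\Phi_\beta$, and the sets $T(a)$ are the same for all $\beta$. By Lemma 8, each of these outputs is a CNF formula with the same number of clauses as $\Psi$.

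Fix an optimal assignment for $\Psi$. For every satisfied clause $c$ choose a variable $a_c$ which satisfies it, and put $T_c=T(c)\cup T(a_c)$. We say that $c$ *watches* the equations in $\mathrm{cl}(T_c)$. There are at most $2\kappa s$ of them.

The image of $M$ has dimension at most $|Q|\le n/2$. So for at least $n/2$ equations $i$ the system $Mx=e_i$ has no solution, and then $\Phi_{e_i}$ is unsatisfiable by Lemma 5. By averaging, one such $i$ is watched by at most a fraction
$$\frac{2\kappa s}{n/2}=\frac{8\kappa^2\log N}{n}$$
of all clauses. Let $\beta=e_i$, and let $\Psi'$ be the corresponding output.

Call an element $a$ of $\Psi$ *safe* if the zero vector is $T(a)$-good. By (A2), the map $a\mapsto0*a$ is injective on the safe elements. By (A3), it sends variables to variables and clauses to clauses. For each safe variable $a$, give $0*a$ the truth value of $a$. Assign the other variables of $\Psi'$ arbitrarily.

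Let $c$ be a satisfied clause which does not watch $i$. The zero vector satisfies all equations in $\mathrm{cl}(T_c)$, so it is $T_c$-good by Lemma 4(c). Hence $c$ and $a_c$ are safe. By (A3), the variable $0*a_c$ occurs in $0*c$ with the same sign as $a_c$ in $c$. Thus $0*c$ is satisfied, and the bound follows. ∎

Call a program a *reduction with gap $g(n)$* if it maps 3CNF formulas to CNF formulas in such a way that, among inputs of size $n$, the image of every satisfiable formula exceeds the image of every unsatisfiable formula in value by at least $g(n)$. We do not require perfect completeness. The PCP theorem provides an ordinary polynomial-time reduction with constant gap.

**Theorem 14.** *Let $q$ be a prime. Every $q$-free choiceless reduction with gap $g(n)$ has width $2^{\Omega(g(n)\,n)}$ on an input of size $n$, for infinitely many $n$. In particular, for reductions of polynomial width we have $g(n)=O(\log n/n)$ infinitely often. There is no reduction with constant gap in first-order logic, FPC or CPT.*

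*Proof.* For a fixed system with $n$ equations, all formulas $\Phi_\beta$ have the same size $n'=\Theta(n)$. Let the reduction use $k\ge2$ variables and have width $N$ on $\Phi_0$. If $N>2^{\delta n/k}$ we are done, since $g\le1$. Otherwise, by Theorem 3(c), the reduction performs the same sequence of interpretations on every $\Phi_\beta$. Lemma 13 then gives $g(n')\le8\kappa^2(\log N)/n$. ∎

The identity map already has gap at least $1/n$. So choiceless reductions of polynomial width improve on doing nothing by at most a logarithmic factor. For constant gap, the trivial reduction which decides satisfiability and outputs one of two fixed formulas is optimal, up to the constant in the exponent.

## 5 Discussion

We have determined the choiceless complexity of two tasks. Deciding gap-3SAT for a sufficiently small constant gap, and reducing 3SAT to a problem with constant gap, both take width $2^{\Theta(n)}$. It follows that every polynomial-time reduction which proves the PCP theorem must use a resource that CPT lacks, such as an ordering of the input.

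Our results leave a difference between Theorems 1 and 2. The first has the optimal exponent and the second has the optimal gap, and we have not obtained both at once. The loss comes from parallel repetition alone. It would disappear if one could satisfy (I)–(IV) with $\ell=3$ and with an arbitrarily small ratio $|Q|/|P|$, and keep the numbers of copies of the equations balanced.

A second question concerns the excluded prime. Our formulas encode linear systems over $\mathbb F_q$, and Lemma 8 needs $p\neq q$. So we do not cover a rank operator which receives the prime as part of its input. Nor do we cover witnessed symmetric choice. Can either of these operators create a constant gap in polynomial time?
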